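\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cP{\mathcal P}
\def\cB{\mathcal B}
\allowdisplaybreaks

\begin{document}
\title{Decoupling and lattice points in convex bodies of dimension three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth convex body of positive curvature dilated by $R$, we show that the lattice point remainder is $O(R^{7/5+\ve})$ in $\R^3$ and $O(R^{16/7+\ve})$ in $\R^4$. The proof is a higher dimensional form of the Bombieri--Iwaniec method. It rests on a weighted mean value theorem over the space of affine lattices, which we derive from a sharp decoupling inequality.
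\end{abstract}
\maketitle

\centerline{\scshape 0. Summary}
\medskip

Let $\cB\subset\R^d$ be a compact convex body with the origin in its interior, whose boundary is $C^\infty$ and has positive Gaussian curvature everywhere. For $z\in\R^d$ put
$$
\Delta(R)=\#\big(R\cB\cap(\Z^d+z)\big)-|\cB|R^d.\eqno{(0.1)}
$$
For $d\geq3$ the expected bound is $R^{d-2+\ve}$. Hlawka \cite{Hl} obtained the exponent $d-2+\frac2{d+1}$, which is $\frac32$ for $d=3$ and $\frac{12}5$ for $d=4$. Van der Corput's method in several variables led to improvements by Kr\"atzel and Nowak \cite{K-N}, by M\"uller \cite{M} and by Guo \cite{G}. Guo's exponents, the best in the literature for general $\cB$ in these two dimensions, are
$$
\tfrac{231}{158}=1.4620\ldots\quad(d=3),\qquad \tfrac{61}{26}=2.3461\ldots\quad(d=4).\eqno{(0.2)}
$$
Stronger results are known for special bodies, such as the sphere \cite{HB}.

In the plane, van der Corput's method was superseded by that of Bombieri and Iwaniec \cite{B-I}, through the work of Iwaniec and Mozzochi \cite{I-M} and of Huxley \cite{H}. Bourgain \cite{B1}, \cite{B2} discovered that the mean values in its `first spacing problem' can be estimated by decoupling; see also \cite{B-W}, \cite{L-Y}. As Guo remarks in \cite{G}, the method has appeared to be confined to two dimensions. We develop a version for hypersurfaces and prove, uniformly in $z$, that
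$$
\Delta(R)\ll R^{\frac75+\ve}\qquad(d=3)\eqno{(0.3)}
$$
and
$$
\Delta(R)\ll R^{\frac{16}7+\ve}\qquad(d=4),\eqno{(0.4)}
$$
where $\frac{16}7=2.2857\ldots$. In each case the saving over Hlawka's exponent is more than twice that in (0.2). The conjectured exponents are not reached, and we make no claim in other dimensions.

Applied to ellipsoids, (0.3) and (0.4) give Weyl's law for the number of eigenvalues up to $\lambda$ of an arbitrary flat torus, with remainder $O(\lambda^{7/10+\ve})$ in dimension three and $O(\lambda^{8/7+\ve})$ in dimension four. For $d=3$ and $0\le\delta\leq1$ we also get
$$
\#\{x\in\Z^3:\operatorname{dist}(x,R\,\partial\cB)\leq\delta\}\ll\delta R^2+R^{\frac75+\ve}.\eqno{(0.5)}
$$

The plan is as follows. We cut $R\,\partial\cB$ into caps and map each cap affinely onto a fixed paraboloid. The information about a cap is then carried by the image of $\Z^d+z$, a point in the space of affine lattices. The first spacing problem becomes a mean value over this whole space, and the second asks how often two caps give nearly the same lattice. We control the mean value at the exponent $2d+8$. This exponent is high enough to allow very large caps, and for such caps the second spacing problem is elementary.

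Section 1 contains the decoupling inequality. It is deduced from the theorem of Guo, Oh, Zhang and Zorin-Kranich on quadratic surfaces \cite{G-O-Z-Z}, by the bilinear scheme of Guo, Li, Yung and Zorin-Kranich \cite{G-L-Y-Z}. Sections 2 and 3 lead to the mean value theorem, Theorem 3. Ordinary moments of this order diverge, so we divide by a weight which measures the number of lattice points actually present. This device is modelled on the refined decoupling of Guth, Iosevich, Ou and Wang \cite{G-I-O-W}. Decoupling has been brought to bear on spaces of lattices before, by way of restricted projection theorems; see Gan, Guo and Wang \cite{G-G-W} and Lindenstrauss, Mohammadi, Wang and Yang \cite{L-M-W-Y}. Section 4 treats the distribution of the caps, and Section 5 completes the proof.

We write $e(t)=e^{2\pi it}$. Implied constants may depend on $\ve$ and $\cB$. A constant $C$ occurring in an exponent depends only on the dimension.

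\section{A decoupling inequality for a cubic surface}

Let $n\geq1$, and set
$$
p=2n+10,\qquad q=p-6=2n+4.
$$
Let $\mathcal Q$ be the space of real polynomials on $\R^n$ of degree at most two without constant term, and let
$$
\cP=\{Q(x)+(v\cdot x)|x|^2:\ Q\in\mathcal Q,\ v\in\R^n\}.
$$
Fix a Euclidean norm on $\cP$ with $\sup_{|x|\leq3}|P(x)|\leq|P|$. Modulo constants, $\cP$ is invariant under the similarities of $\R^n$.

For a cube $\theta$ with centre $c_\theta$ and concentric double $2\theta$, put $[P]_\theta=\sup_{2\theta}|P-P(c_\theta)|$ and
$$
U(\theta)=\{\xi\in\cP^*:\ |\xi(P)-P(c_\theta)|\leq2[P]_\theta\ \text{ for all }P\in\cP\}.
$$
If $\theta$ has side $1/W$ and lies in a bounded region, then $U(\theta)$ contains a $cW^{-3}$-neighborhood of the evaluations at the points of $2\theta$. If $\theta\subset\sigma$, then
\be\label{1.1}
|\xi(P)-P(c_\sigma)|\leq5[P]_\sigma\qquad(\xi\in U(\theta)).
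\ee

\begin{theorem}
Let $W$ be a power of $2$ and let $\theta$ run over the dyadic subcubes of $[0,1]^n$ of side $1/W$. If $f_\theta$ is a Schwartz function on $\cP$ with Fourier support in $U(\theta)$, then
\be\label{1.2}
\Big\|\sum_\theta f_\theta\Big\|_p^p\ll W^{n(n-1)+\ve}\Big(\sum_\theta\|f_\theta\|_p^{p/6}\Big)^6.
\ee
\end{theorem}

By translation invariance, $[0,1]^n$ may be replaced by any bounded region.

\subsection{The quadratic input}

Let $\kappa$ run over a partition of a unit cube into cubes of side $\varrho$. Let $g_\kappa$ be functions on $\mathcal Q$ whose frequencies $\xi$ satisfy, for some $A\geq1$,
$$
|\xi(Q)-Q(c_\kappa)|\leq A\big(\varrho|\nabla Q(c_\kappa)|+\varrho^2|Q|\big)\qquad(Q\in\mathcal Q).
$$
Then
\be\label{1.3}
\Big\|\sum_\kappa g_\kappa\Big\|_q^q\ll A^C\varrho^{-n(n-1)-\ve}\Big(\sum_\kappa\|g_\kappa\|_q^{q/3}\Big)^3.
\ee
Indeed, \cite[Theorem 1.1]{G-O-Z-Z} states that for $2\leq s\leq q$ the $\ell^sL^q$ decoupling exponent of the graph of a system of quadratic forms is
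$$
\max\Big\{k\Big(1-\frac1q-\frac1s\Big)-l\Big(\frac12-\frac1q\Big)-\frac{2c}q\Big\}.
$$
The maximum is over the $(k,l,c)$ for which some subsystem of codimension $c$, restricted to some $k$-dimensional subspace, depends on $l$ linear forms only. For the system of all quadratic forms we have $2c\geq k(k+1)-l(l+1)$. With $s=q/3$, the exponent multiplied by $q$ is therefore at most
$$
\max_{0\le l\leq k\leq n}\{k(2n-1-k)-l(n-l)\}=n(n-1).
$$
The factor $A^C$ comes from applying this at a scale comparable to $A\varrho$ and then using the triangle inequality.

\subsection{Reduction to a bilinear estimate}

Let $D(W)W^{n(n-1)}$ be the best constant in \eqref{1.2}, and let $\eta$ be the least non-negative number with $D(W)\ll W^{\eta+\ve}$ for all $\ve$. Suppose that $\eta>0$. Fix a large integer $J$, let $K$ be the largest power of $4$ with $K^{3^J}\leq W$, and put $r_i=K^{-3^i}$ for $0\leq i\leq J$. Write $f_\sigma=\sum_{\theta\subset\sigma}f_\theta$.

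Discard the $f_\theta$ whose norm is less than $W^{-n}$ times the largest, and pigeonhole from the fine scales to the coarse ones. At the cost of a power of $\log W$, we may assume that $\|f_\theta\|_p\sim1$ for $M$ cubes $\theta$, that the other $f_\theta$ vanish, and that each occupied dyadic $r_i$-cube contains $\sim M_i$ of these $\theta$. The definition of $U(\theta)$ is compatible with rescaling. So an $r_i$-cube $\sigma$ satisfies
\be\label{1.4}
\|f_\sigma\|_p^p\ll D(r_iW)Y_i,\qquad Y_i=(r_iW)^{n(n-1)}M_i^6.
\ee
With $\tau,\tau'$ denoting $r_0$-cubes, we have the pointwise inequality (cf.\ \cite{B-G})
\be\label{1.5}
\Big|\sum_\theta f_\theta\Big|^p\ll\sum_\tau|f_\tau|^p+K^C\sum_{\operatorname{dist}(\tau,\tau')\geq1/K}|f_\tau|^6|f_{\tau'}|^q.
\ee
The first sum has integral $O(D(W/K)W^{n(n-1)}M^6)$. For the second, define
$$
B_i=\sup\int|f_\sigma(P)|^6|f_{\sigma'}(P+P_0)|^q\,dP,
$$
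the supremum being over $P_0\in\cP$ and $r_i$-cubes $\sigma,\sigma'$ at distance at least $1/K$.

\subsection{Iteration}

Let $i<J$, $r=r_i$ and $m=M_i/M_{i+1}$. By H\"older's inequality and symmetry, $B_i$ is at most the supremum of $\int|f_\sigma|^2|g|^{p-2}$, where $g$ is a translate of $f_{\sigma'}$.

Split $\sigma$ into $r^3$-cubes $\sigma_1$, of which $O(m)$ are occupied. Apply a frequency of $f_{\sigma_1}g^{p/2-1}$ to the $n$ components of $(x-c_{\sigma'})|x-c_{\sigma'}|^2$, with constant terms removed. By \eqref{1.1} the result is $(c_{\sigma_1}-c_{\sigma'})|c_{\sigma_1}-c_{\sigma'}|^2+O(r^3)$, up to a vector independent of $\sigma_1$. These Fourier supports therefore overlap $O(K^C)$ times. Plancherel's theorem and H\"older's inequality give
\be\label{1.6}
\int|f_\sigma|^2|g|^{p-2}\ll K^Cm\max_{\sigma_1}\Big(\int|f_{\sigma_1}|^6|g|^q\Big)^{\frac13}\Big(\int|g|^p\Big)^{\frac23}.
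\ee

Next we decouple $g$. Let $b=c_{\sigma_1}$ and $H=\{P\in\cP:\nabla P(b)=0\}$, so that $\dim H=\dim\mathcal Q$. For $a\neq b$, the map $P\mapsto(\nabla P(a),\nabla^2P(a))$ is injective on $H$. For an element of the kernel equals $P(a)+(v\cdot(x-a))|x-a|^2$, and its gradient at $b=a+w$ is $|w|^2v+2(v\cdot w)w$, which vanishes only when $v=0$. By similarity, the inverse map has norm $O(K^C)$ for $a\in\sigma'$.

Fix a coset of $H$ and cover it with boundedly overlapping balls $B$ of radius $r^{-6}$. Let $\chi_B$ be a Schwartz function adapted to $B$, with $|\chi_B|\geq1$ on $B$ and with frequencies of size at most $r^6$. Write $g_\kappa$ for the part of $g$ coming from $\kappa\subset\sigma'$. We pass from side $s$ to side $s'$ in the three steps
$$
(s,s')=(r,r^{3/2}),\quad(r^{3/2},r^2),\quad(r^2,r^3).
$$
Let $\kappa$ have side $s$ and centre $a$. For $P\in H$ write
$$
P(a+sy)=P(a)+Q(y)+s^3(v\cdot y)|y|^2.
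$$
This identifies $H$ with $\mathcal Q$, and $|P|\ll K^Cs^{-2}|Q|$. Let $\kappa'\subset\kappa$ have side $s'=\varrho s$ and centre $a+sc$. By \eqref{1.1}, the frequencies of $g_{\kappa'}\chi_B$ along the coset satisfy
$$
|\xi(P)-P(a)-Q(c)|\ll\varrho|\nabla Q(c)|+\varrho^2|Q|+(s^3+r^6)|P|.
$$
The last term is $O(K^C\varrho^2|Q|)$, so \eqref{1.3} applies. After the three steps, with $\kappa$ now running over $r^3$-cubes,
$$
\int|g\chi_B|^q\ll K^CW^\ve r^{-2n(n-1)}\Big(\sum_{\kappa\subset\sigma'}\Big(\int|g_\kappa\chi_B|^q\Big)^{\frac13}\Big)^3.
$$
By \eqref{1.1} again, the frequencies of $f_{\sigma_1}$ along the coset lie in a ball of radius $O(r^6)$. Hence
$$
\sum_B\Big(\sup_B|f_{\sigma_1}|^6\Big)|\chi_B|^q\ll|f_{\sigma_1}|^6*w
$$
for a probability density $w$ on $H$. Multiply the preceding inequality by $\sup_B|f_{\sigma_1}|^6$, sum over $B$ and integrate over the cosets, using Minkowski's inequality. We obtain
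\be\label{1.7}
\int|f_{\sigma_1}|^6|g|^q\ll K^CW^\ve r^{-2n(n-1)}m^3B_{i+1}.
\ee
Since $Y_i/Y_{i+1}=r^{-2n(n-1)}m^6$, the estimates \eqref{1.4}, \eqref{1.6}, \eqref{1.7} combine to give
$$
\frac{B_i}{Y_i}\ll K^CW^\ve\Big(\frac{B_{i+1}}{Y_{i+1}}\Big)^{\frac13}(r_iW)^{\frac23\eta}.
$$
Also $B_J\ll Y_J$, because $r_JW\ll_J1$. As $r_i^{3^{-i}}=1/K$, iteration yields
$$
B_0\ll K^{C-\frac23\eta J}W^{\eta+\ve}Y_0
$$
with $C$ independent of $J$. For $J$ large, \eqref{1.5} now shows that $D(W)\ll W^{\eta+\ve}(K^{-\eta}+K^{-1})$. This contradicts the definition of $\eta$ and proves Theorem 1.

\medskip
\noindent{\bf Remark.}
For $n=1$, \eqref{1.2} is decoupling for the twisted cubic \cite{B-D-G}. For $n=2$, replacing $|x|^2$ by $x_1x_2$ gives one of the monomial systems studied in \cite{G-Z}.

\section{Affine lattices and the paraboloid}

From now on $d\in\{3,4\}$ and $n=d-1$. Thus $p=14$ or $16$, and $p\leq5d$.

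Let $G=SL_d(\R)\ltimes\R^d$. Let $X_V$ be the space of affine lattices in $\R^d$ of covolume $1/V$, with its $G$-invariant probability measure. For $\Lambda\in X_V$, let $\Lambda^*$ be the dual of $\Lambda-\Lambda$. We use two consequences of the formulas of Siegel \cite{Si} and Rogers \cite{R}. For a Borel set $\Omega$, the mean number of nonzero points of $\Lambda^*$ in $\Omega$ is $|\Omega|/V$. The mean number of affinely independent $n$-tuples in $\Lambda\cap\Omega$ is $(V|\Omega|)^n$.

Write $x=(x',x_d)$ and $u(x)=x_d-|x'|^2$. For $c\in\R^n$ and $L\geq1$ put
$$
h_{c,L}(x)=\big(L(x'-c),\ L^2(x_d-2c\cdot x'+|c|^2)\big).
$$
Then $u\circ h_{c,L}=L^2u$ and $h_{c',L'}h_{c,L}=h_{c+c'/L,LL'}$. The map $h_{c,L}:X_V\to X_{V/L^{d+1}}$ preserves measure. For bounded $c$ and $g\in G$,
\be\label{2.1}
\|h_{c,L}\,g\,h_{c,L}^{-1}-1\|\ll L^2\|g-1\|.
\ee

Fix a small $\ve>0$. Let $\rho$ be large and $\rho\leq V\leq\rho^{12}$. Set
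$$
E=V/\rho,\qquad V_*=E\rho^{-n/2}.
$$
Let $W$ be the power of $2$ in $[\rho^\ve,2\rho^\ve)$ and let $K=W^4$. Define
$$
\rho_j=\rho W^{-2j},\qquad V_j=VW^{-(d+1)j},\qquad E_j=V_j/\rho_j=EW^{-nj}
$$
for $0\leq j\leq J$, where $W^9\leq\rho_J<W^{11}$. Then $J\leq1/\ve$ and $V_*\leq V_J\leq W^CV_*$. Put $L_j=W^{J-j}$.

At level $j$ we use the coordinates $(y,s)=(x',\rho_ju(x)/K)$. Let $\Omega_j$ be the region $|y|\leq2$, $|s|\leq5j+1$, and let $k_j=\lceil13/\ve\rceil+(d+1)(J-j)$. For $\Lambda\in X_{V_j}$ define
\be\label{2.2}
F_j(\Lambda)=\sup_a\Big|\sum_{x\in\Lambda}a(y,s)\,e\big(\rho_ju(x)\big)\Big|,
\ee
where $a$ ranges over the functions supported in $\Omega_j$ whose $C^{k_j}$-norm in $(y,s)$ is at most $1$.

\subsection{Perturbations}

The link with Section 1 is that a small affine motion of the lattice changes the phase in \eqref{2.2} by an element of $\cP$. Consider the traceless linear map
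$$
Y(x)=(Ax'+bx_d,\ c\cdot x'-x_d\operatorname{tr}A),
$$
with $A$ symmetric and $b,c\in\R^n$. Then $Y\cdot\nabla u=P(x')-(\operatorname{tr}A+2b\cdot x')u$, where
$$
P(y)=c\cdot y-y\cdot(2A+\operatorname{tr}A)y-2(b\cdot y)|y|^2.
$$
Each $P\in\cP$ arises from exactly one such $Y=Y_P$. At level $j$ put $g_P=\exp(Y_P/\rho_j)$. For $|P|\leq K$ and bounded $(y,s)$,
\be\label{2.3}
(g_Px)'=y+O(K/\rho_j),\qquad\rho_ju(g_Px)=Ks+P(y)+O(K^2/\rho_j).
\ee
Here the error terms are polynomials in $(y,s)$ of bounded degree, with coefficients of the indicated size. Note that $K^2/\rho_j\leq1/W$.

\subsection{Weights}

For $\Lambda\in X_{V_J}$ and $r\geq1$, let $m_r(\Lambda)$ be the number of $x\in\Lambda$ with $|x|\leq r$. Let $m_r^*(\Lambda)$ be the number of $\xi\in\Lambda^*$ with $0<|\xi|\leq rW^{12}$. Poisson summation gives $m_5\ll V_J(1+m_5^*)$. Define
$$
\beta_r=\begin{cases}m_r^d&\text{if }V_*\leq1\quad\text{(the sparse case)},\\
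1+V_J^2(m_r^*)^d&\text{if }V_*>1\quad\text{(the dense case)}.\end{cases}
$$
In both cases $\beta_r$ is rotation invariant, and
\be\label{2.4}
\beta_r(g\Lambda)\leq\beta_{2r}(\Lambda)
\ee
for $g$ in a fixed neighborhood of the identity. With $r_j=10\cdot2^{J-j}$, set
$$
\sigma_j(\Lambda)=L_j^n\int_{|c|\leq5}\beta_{r_j}(h_{c,L_j}\Lambda)\,dc,\qquad\Phi_j=F_j^p\,\sigma_j^{-5}\qquad(\Lambda\in X_{V_j}).
$$
We take $\Phi_j=0$ where $F_j=0$.

Suppose that $\Lambda$ has $t$ points with $|y-c_0|\leq1/L_j$ and $s\ll1$, where $|c_0|\leq4$. Then $m_5(h_{c,L_j}\Lambda)\geq t$ for $|c-c_0|\leq1/L_j$. So
\be\label{2.5}
\sigma_j(\Lambda)\gg t^d\ \text{ (sparse case)},\qquad\sigma_j(\Lambda)\gg(t/V_J)^d\ \text{ (dense case)}.
\ee
In particular $\sigma_j>0$ wherever $F_j\neq0$. Since $p\leq5d$, the pigeonhole principle also gives the crude bound
\be\label{2.6}
\#\{x\in\Lambda:|y|\leq4,\ s\ll1\}^p\ll\rho^C\sigma_j(\Lambda)^5.
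\ee

Let $j<J$. Let $\theta$ run over the dyadic $1/W$-cubes with $|c_\theta|\leq4$, and put $h_\theta=h_{c_\theta,W}$. If $|P|,|P'|\leq K$, then by \eqref{2.1} the conjugate of $g_{P'}g_P^{-1}$ by $h_{c,L_j}$ is within $O(K/\rho_J)$ of the identity. By \eqref{2.4},
$$
\beta_{r_{j+1}}(h_{c,L_j}g_{P'}\Lambda)\leq\beta_{r_j}(h_{c,L_j}g_P\Lambda).
$$
Integrate this over $|c-c_\theta|\leq5/W$ and sum over $\theta$. The result is
\be\label{2.7}
\sum_\theta\ \sup_{|P'|\leq K}\sigma_{j+1}(h_\theta g_{P'}\Lambda)\ll\sigma_j(g_P\Lambda)\qquad(|P|\leq K).
\ee

\section{A mean value theorem on the space of lattices}

We first pass from level $j<J$ to level $j+1$, for a fixed $\Lambda\in X_{V_j}$.

Let $\Omega_j'$ be the region $|y|\leq3$, $|s|\leq5j+4$. Let $\chi(y,s)$ be a smooth cutoff supported there and equal to $1$ for $|y|\leq\frac52$, $|s|\leq5j+3$. Let $\chi_\theta(y)$ be a smooth partition of unity adapted to the cubes $2\theta$. For $\nu\in\Z^d$ put
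$$
S_{\nu,\theta}(P)=\sum_{x\in\Lambda}\chi_\theta(y)\chi(y,s)\,e\Big(\frac{\nu\cdot(y,s)}{20J}\Big)\,e\big(Ks+P(y)\big).
$$
Let $|P|\leq K$. By \eqref{2.3}, a sum competing for $F_j(g_P\Lambda)$ has the form $\sum_{x\in\Lambda}\tilde a(y,s)e(Ks+P(y))$. Here $\tilde a$ is bounded in $C^{k_j}$ and supported where $\chi=1$. Expanding $\tilde a$ in a Fourier series gives
\be\label{3.1}
F_j(g_P\Lambda)\ll\sum_\nu(1+|\nu|)^{-k_j}\Big|\sum_\theta S_{\nu,\theta}(P)\Big|.
\ee
Conversely, express $S_{\nu,\theta}(P)$ in terms of the level $j+1$ coordinates of $h_\theta g_Px$. By \eqref{2.3} these are $(W(y-c_\theta),\,s+P(y)/K)+o(1)$. The inverse change of variables has bounded derivatives, and the new amplitude is supported in $\Omega_{j+1}$, since $\sqrt n<2$. Hence
\be\label{3.2}
S_{\nu,\theta}(P)\ll(1+|\nu|)^{k_{j+1}}F_{j+1}(h_\theta g_P\Lambda).
\ee

Take a Schwartz function $\phi$ on $\cP$ with $|\phi|\geq1$ on the unit ball and with Fourier support in a small ball about the origin. Theorem 1 applies to the functions $S_{\nu,\theta}(P)\phi(P/W^3)$. Let $\mu$ be the restriction of $W^{-3\dim\cP}|\phi(P/W^3)|^p\,dP$ to $|P|\leq K$. It has mass $O(1)$, and the omitted part has mass $O_A(\rho^{-A})$ for every $A$. The sum over $\nu$ converges because $k_j-k_{j+1}=d+1$. So \eqref{3.1} and \eqref{3.2} give
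\be\label{3.3}
\operatorname*{avg}_{|P|\leq W^3}F_j(g_P\Lambda)^p\ll W^{n(n-1)+\ve}\Big(\sum_\theta I_\theta^{1/6}\Big)^6+\rho^{-A}\#(\Lambda\cap\Omega_j')^p,
\ee
where $I_\theta=\int F_{j+1}(h_\theta g_P\Lambda)^p\,d\mu(P)$.

Let $s_\theta$ be the supremum in \eqref{2.7}. If $s_\theta=0$, then $I_\theta=0$ and we omit $\theta$. By H\"older's inequality,
$$
\Big(\sum_\theta I_\theta^{1/6}\Big)^6\leq\Big(\sum_\theta I_\theta s_\theta^{-5}\Big)\Big(\sum_\theta s_\theta\Big)^5.
$$
Divide \eqref{3.3} by $\inf_{|P|\le W^3}\sigma_j(g_P\Lambda)^5$, and use \eqref{2.7} and \eqref{2.6}. (This infimum is positive unless $\Lambda\cap\Omega_j'$ is empty, when there is nothing to prove.) We arrive at the following inequality.

\begin{lemma}
For $j<J$ and every $\Lambda\in X_{V_j}$,
\be\label{3.4}
\operatorname*{avg}_{|P|\leq W^3}\Phi_j(g_P\Lambda)\ll W^{n(n-1)+\ve}\sum_\theta\int\Phi_{j+1}(h_\theta g_P\Lambda)\,d\mu(P)+\rho^{-10}.
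\ee
\end{lemma}

Now integrate over $\Lambda$. The maps $g_P$ and $h_\theta$ preserve measure, and there are $O(W^n)$ cubes $\theta$.

\subsection{The dense case}

Iterating \eqref{3.4} and using $W^J\leq\rho^{1/2}$, we get
\be\label{3.5}
\int\Phi_0\ll\rho^{\frac12n^2+\ve}\int\Phi_J+1.
\ee
At the last level, $F_J\leq m_5$ and $\sigma_J\gg\beta_5$. If $m_5^*\geq1$, then $F_J\ll V_Jm_5^*$, so $\Phi_J\ll V_J^{p-10}=V_J^{2n}$. By Siegel's formula this happens on a set of measure $O(W^C/V_J)$.

If $m_5^*=0$, apply Poisson summation to \eqref{2.2}. The Fourier transform of the summand is $O(K^{-k_J})$ at the origin and $O((\rho_J/|\xi|)^{k_J})$ elsewhere. As $\Lambda^*$ is $W^{12}$-separated and $\rho_J<W^{11}$, we find $F_J\ll V_JW^{-k_J}\leq1$, and so $\Phi_J\ll1$.

Thus $\int\Phi_J\ll W^CV_*^{2n-1}$, and \eqref{3.5} is $O(\rho^{C\ve}E^nV_*^{n-1})$.

\subsection{The sparse case}

Here \eqref{3.5} would be wasteful, because $\int\Phi_J$ is dominated by lattices with a single point near the paraboloid. We remove such lattices at every level.

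Let $\mathcal C_j$ be the set of $\Lambda\in X_{V_j}$ with $n$ affinely independent points in $\Omega_j$. Define $\mathcal C_j'$ in the same way from $\Omega_j'$. By Rogers' formula both sets have measure $O((KE_j)^n)$.

If $\Lambda\notin\mathcal C_j$, then $\Lambda\cap\Omega_j$ lies on a line, since $n\leq3$. A line meets the region $|s|\le5j+1$ in at most two segments, and along each of them $y$ varies by $O((K/\rho_j)^{1/2})=o(1/L_j)$. Hence \eqref{2.5} gives $\sigma_j(\Lambda)\gg\#(\Lambda\cap\Omega_j)^d$, and
\be\label{3.6}
\Phi_j\ll1\quad\text{outside }\mathcal C_j.
\ee

Put $A_j=\int_{\mathcal C_j}\Phi_j$. If $g_P\Lambda\in\mathcal C_j$ with $|P|\leq W^3$, then $\Lambda\in\mathcal C_j'$. So we need only integrate \eqref{3.4} over $\mathcal C_j'$. With \eqref{3.6} at level $j+1$, this gives
$$
A_j\ll W^{n^2+\ve}\big(A_{j+1}+(KE_j)^n\big)+\rho^{-10}.
$$
At the last level $F_J\leq m_5$ and $\sigma_J\gg m_5^d$, so $\Phi_J\ll1$ and $A_J\ll(KE_J)^n$. Since $W^{n^2j}E_j^n=E^n$, iteration gives $A_0\ll\rho^{C\ve}E^n$. By \eqref{3.6}, the complement of $\mathcal C_0$ contributes $O(1)$, and $E\geq1$.

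The two cases together establish

\begin{theorem}
For $d\in\{3,4\}$ and $\rho\leq V\leq\rho^{12}$,
\be\label{3.7}
\int_{X_V}\frac{F_0(\Lambda)^{2d+8}}{\sigma_0(\Lambda)^5}\,d\Lambda\ll\rho^{C\ve}E^{d-1}(1+V_*)^{d-2}.
\ee
\end{theorem}

\noindent{\bf Remark.}
Up to powers of $W$, the sum $F_0$ has $E$ terms on average, and $\sigma_0$ has mean value $E$. Since $\frac p2-5=d-1$, the bound \eqref{3.7} expresses square root cancellation when $V_*\leq1$.

\section{Sums over lattice points near a convex surface}

Let $\gamma$ be the gauge function of $\cB$, so that $R\cB=\{\gamma\leq R\}$. Let $Z(R,\delta)$ be the number of $x\in\Z^d+z$ with $|\gamma(x)-R|\leq\delta$. Let $\psi$ lie in a bounded set of Schwartz functions on $\R$, with $\hat\psi$ supported in $\frac12\leq|\lambda|\leq2$. We estimate
$$
S(T)=\sum_{x\in\Z^d+z}\psi\big(T(\gamma(x)-R)\big),\qquad R^{2/5}\leq T\leq R^{3/4}.
$$

\subsection{Dissection into caps}

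Put
$$
N=(R^2/T)^{1/3},\qquad\bar\rho=R/N=TN^2/R=(RT)^{1/3},\qquad V=N^{d+1}/R.
$$
Choose a maximal $cN$-separated set $\{x_i\}$ on $R\,\partial\cB$, with $c$ a small constant. It has $O(\bar\rho^{\,n})$ points, and the unit normals $\omega_i$ at these points are $\gg1/\bar\rho$ apart. Take a smooth partition of unity, homogeneous of degree zero, adapted to the caps of radius $2cN$ about the $x_i$.

Write $x=x_i+v+w\omega_i$ with $v\perp\omega_i$. Taylor's formula gives
$$
\gamma(x)-R=\gamma_i\Big(w+\frac{|Q_iv|^2}R\Big)+O\Big(\frac{|v|^3}{R^2}+\frac{|v||w|+w^2}R\Big).
$$
Here $\gamma_i\sim1$, and the linear map $Q_i:\omega_i^\perp\to\R^n$ and its inverse are bounded. Define
$$
A_ix=\big(Q_iv/N_i,\ -Rw/N_i^2\big),\qquad\Lambda_i=A_i(\Z^d+z),
$$
with $N_i\sim N$ chosen so that $\Lambda_i\in X_V$. Then
\be\label{4.1}
T\big(\gamma(A_i^{-1}x)-R\big)=-\gamma_i'\bar\rho\,u(x)+\epsilon_i(x),
\ee
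where $\gamma_i'\sim1$, and $\epsilon_i$ and all its derivatives are $O(1)$ on bounded sets.

Terms of $S(T)$ with $T|\gamma-R|>R^\ve$ are negligible. So in the $i$-th piece we may insert a smooth cutoff to $|x'|\leq1$, $|\bar\rho u|\leq c'\bar\rho^{\,4\ve}$, with $c'$ small. Apply Fourier inversion to $\psi$, rescaling the frequency variable by $\gamma_i'$, and absorb the factor containing $\epsilon_i$ into the amplitude. Sum over $i$ inside the frequency integral. After a complex conjugation if necessary, we find one value $\rho\sim\bar\rho$, common to all the caps, such that
\be\label{4.2}
S(T)\ll1+\sum_i|S_i|,\qquad S_i=\sum_{x\in\Lambda_i}a_i\big(x',\rho u(x)/K\big)\,e\big(\rho u(x)\big).
\ee
The $a_i$ have bounded derivatives of every order and are supported in $|y|\leq1$, $|s|\leq\frac12$.

We use the notation of Section 2 with this $\rho$ and $V$. We have $\rho\leq V\leq\rho^{12}$ and
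\be\label{4.3}
E\sim\frac{R^n}{T\rho^n},\qquad V_*\sim R^{\frac n2}T^{-\frac n2-1}.
\ee
With $L=L_0$, put
$$
\sigma^{(i)}=L^n\int_{|c|\leq6}\beta_{2r_0}(h_{c,L}\Lambda_i)\,dc.
$$
Caps with $\sigma^{(i)}=0$ have $S_i=0$ and are omitted.

\subsection{The second spacing problem}

The rotations of $x'$ and the maps $h_{c,1}$ generate a closed subgroup $G_0$ of $G$ which preserves $u$. Its codimension is $\kappa=8$ for $d=3$ and $\kappa=13$ for $d=4$. Let $\mathcal U$ be the set of $g_1g_0$, where $\|g_1-1\|\leq1/\rho$ and $g_0$ lies in a small fixed neighborhood of the identity in $G_0$. Its Haar measure is $\sim\rho^{-\kappa}$.

An element $g\in\mathcal U$ changes $\rho u$ by a polynomial with bounded coefficients, so $F_0(g\Lambda_i)\gg|S_i|$. By \eqref{2.1} and \eqref{2.4}, also $\sigma_0(g\Lambda_i)\leq\sigma^{(i)}$. The stabilizer of $\Lambda_i$ in $G$ has covolume $\sim1/V$. Unfolding, we obtain
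\be\label{4.4}
\frac{|S_i|^p}{(\sigma^{(i)})^5}\ll\rho^\kappa\int_{\mathcal U}\Phi_0(g\Lambda_i)\,dg\ll\frac{\rho^\kappa}V\int_{X_V}\Phi_0(\Lambda)\,\#\{g\in\mathcal U:g\Lambda_i=\Lambda\}\,d\Lambda.
\ee

We claim that each $\mathcal U\Lambda_i$ meets $O(1)$ of the sets $\mathcal U\Lambda_k$. Suppose that $g\Lambda_i=g'\Lambda_k$ with $g,g'\in\mathcal U$. Then $g'^{-1}g$ is within $O(1/\rho)$ of a bounded element of $G_0$. So its linear part $B$ is bounded, and the first $n$ entries in the last column of $B$ are $O(1/\rho)$. The linear part of $A_i$ is $N^{-1}DM_i$, where $D=\operatorname{diag}(1,\ldots,1,\bar\rho)$, the matrices $M_i^{\pm1}$ are bounded, and the last row of $M_i$ is parallel to $\omega_i$. Hence
$$
M=M_k^{-1}(D^{-1}BD)M_i\in GL_d(\Z).
$$
Now $D^{-1}BD$ is bounded, so there are only $O(1)$ possibilities for $M$. Moreover the first $n$ entries in the last row of $D^{-1}BD$ are $O(1/\rho)$. Thus $M^t\omega_k$ makes an angle $O(1/\rho)$ with $\pm\omega_i$. This leaves $O(1)$ values of $k$ for each $M$, and proves the claim.

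Take $k=i$ in this argument. The solutions $g\in\mathcal U$ of $g\Lambda_i=\Lambda$ have $O(1)$ different linear parts. Two solutions with the same linear part differ by a translation in $\Lambda_i-\Lambda_i$. This translation is within $O(1/\rho)$ of $G_0$, so its length is $O(1/\rho)$. The number of solutions is therefore $O(\mu_i)$, where
$$
\mu_i=\#\{v\in\Z^d:\ |v|\ll N/\rho,\ |v\cdot\omega_i|\ll1/T\}\geq1.
$$
We have $N/\rho\ll R^{1/15}$, and a given $v\neq0$ is counted for $O(\rho^n(T^{-1}+\rho^{-1}))$ values of $i$. Summing \eqref{4.4} gives

\begin{lemma}
We have $\sum_i\mu_i\ll\rho^n$ and
$$
\sum_i\frac{|S_i|^p}{\mu_i(\sigma^{(i)})^5}\ll\frac{\rho^\kappa}V\int_{X_V}\Phi_0.
$$
\end{lemma}

\subsection{The total weight}

Put $\ell=N/L$ and $\tau=\ell^2/R$. Then $\tau\sim\rho_J/T$ and $\ell^n\tau=V_J$. The linear part of $h_{c,L}A_i$ maps $v$ to a vector of length comparable to
$$
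|v|_\omega=\big(|v|^2/\ell^2+(v\cdot\omega)^2/\tau^2\big)^{1/2},
$$
where $\omega=\omega(i,c)$ is the unit vector parallel to $\omega_i+2(N_i/R)Q_i^tc$. For $f\geq0$ on the unit sphere,
\be\label{4.5}
\sum_iL^n\int_{|c|\leq6}f(\omega(i,c))\,dc\ll(R/\ell)^n\int f(\omega)\,d\omega.
\ee

Let $\Gamma\subset\Z^d$ be a primitive sublattice of rank $k$ and covolume $|\Gamma|$, and let $\pi_\Gamma$ be the orthogonal projection onto its span. Its covolume for the norm $|\cdot|_\omega$ is
$$
|\Gamma|_\omega=|\Gamma|\,\ell^{-k}\big(1+|\pi_\Gamma\omega|^2\ell^2/\tau^2\big)^{1/2}.
$$
Let $\alpha_k(\omega)$ be the sum of $|\Gamma|_\omega^{-d}$ over all such $\Gamma$ with $|\Gamma|\leq R^{d+1}$. Then
\be\label{4.6}
\int\alpha_k(\omega)\,d\omega\ll V_J^k\log R\qquad(0\leq k\leq d).
\ee
This is immediate for $k=0$ and $k=d$. Otherwise the set $|\pi_\Gamma\omega|\leq t$ has measure $O(t^k)$, so
$$
\int|\Gamma|_\omega^{-d}\,d\omega\ll|\Gamma|^{-d}\ell^{kd}(\tau/\ell)^k=|\Gamma|^{-d}V_J^k.
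$$
By Schmidt's theorem \cite{Sc} there are $O(H^d)$ primitive sublattices with $|\Gamma|\leq H$, and \eqref{4.6} follows.

We also need a standard fact. If a lattice has $t\geq1$ nonzero vectors of length at most $r$, where $r\geq1$, then it has a nonzero primitive sublattice of covolume $O(r^d/t)$. One takes the primitive sublattice spanned by these vectors and applies Minkowski's second theorem.

In the sparse case, apply this to the differences of the points counted by $m=m_{2r_0}(h_{c,L}\Lambda_i)$. It gives
$$
m^d\ll m+\sum_{k\geq1}\alpha_k(\omega).
$$
By \eqref{4.1}, a point $x\in\Z^d+z$ counted by $m$ has $|\gamma(x)-R|\ll\tau$. It is counted for $O(1)$ values of $i$, and for a set of $c$ of measure $O(L^{-n})$. So the first term contributes $O(Z(R,O(\tau)))$ to $\sum_i\sigma^{(i)}$. Since $V_J\leq W^C$, the second term has mean value $O(W^CV_J)$ on the sphere.

In the dense case, apply the same fact to the dual lattice. A nonzero primitive sublattice of the dual is the annihilator of some $\Gamma$ of rank $k<d$, and its covolume is $\sim V_J|\Gamma|_\omega$. Hence
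$$
(m^*_{2r_0})^d\ll W^CV_J^{-d}\sum_{k<d}\alpha_k(\omega).
$$
As $V_J\geq1$, it follows from \eqref{4.6} that $\beta_{2r_0}$ is majorized by a function of $\omega$ with mean value $O(W^CV_J)$.

In both cases the $\Gamma$ which occur have $|\Gamma|_\omega\ll W^C$, so the restriction $|\Gamma|\leq R^{d+1}$ is satisfied. Now use \eqref{4.5} and $(R/\ell)^nV_J=R^n\tau$.

\begin{lemma}
We have
$$
\sum_i\sigma^{(i)}\ll R^{C\ve}\,\frac{R^n}T+Z(R,R^{C\ve}/T).
$$
\end{lemma}

\subsection{Combining the estimates}

Since $\mu_i\geq1$, H\"older's inequality gives
$$
\Big(\sum_i|S_i|\Big)^p\leq\Big(\sum_i\frac{|S_i|^p}{\mu_i(\sigma^{(i)})^5}\Big)\Big(\sum_i\sigma^{(i)}\Big)^5\Big(\sum_i\mu_i\Big)^{p-6}.
$$
Insert Theorem 3 and Lemmas 4 and 5, and rename $\ve$. With
$$
\Theta=1+TR^{-n}Z(R,R^\ve/T),
$$
the right side is
$$
\ll R^\ve\rho^{\kappa-1+n(p-6)}E^{n-1}(1+V_*)^{n-1}(R^n/T)^5\Theta^5.
$$
By \eqref{4.3}, the factor multiplying $R^\ve\Theta^5$ is comparable to
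$$
\rho^{21}\Big(\frac{R^2}T\Big)^6\Big(1+\frac R{T^2}\Big)\quad(d=3),\qquad
\rho^{36}\Big(\frac{R^3}T\Big)^7\Big(1+\frac{R^3}{T^5}\Big)\quad(d=4).
$$
As $\rho^3\sim RT$, we have proved

\begin{theorem}
For $R^{2/5}\leq T\leq R^{3/4}$,
\begin{align}
|S(T)|^{14}&\ll R^\ve\big(R^{19}T+R^{20}T^{-1}\big)\Theta^5&&(d=3),\label{4.7}\\
|S(T)|^{16}&\ll R^\ve\big(R^{33}T^5+R^{36}\big)\Theta^5&&(d=4).\label{4.8}
\end{align}
\end{theorem}

\section{On the lattice point remainder}

Put $\vartheta_3=\frac75$ and $\vartheta_4=\frac{16}7$. Theorem 6 implies
\be\label{5.1}
S(T)\ll R^{\vartheta_d+\ve}\,\Theta^{5/p}\qquad\text{for }R^{2/5}\leq T\leq R^{n-\vartheta_d}.
\ee
The factor $\Theta$ is itself controlled by $\Delta$, and we remove it by a bootstrap.

Let $\vartheta\leq n$ be the infimum of the exponents admissible for $\Delta(R)$, uniformly in $z$. Suppose that $\eta=\frac12(\vartheta-\vartheta_d)$ is positive. Take $\ve$ much smaller than $\eta$, and set
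$$
T_0=R^{2/5},\qquad T_1=R^{n-\vartheta+\eta}=R^{n-\vartheta_d-\eta}.
$$
We have $Z(R,\delta)\ll R^n\delta+R^{\vartheta+\ve}$ for $\delta\leq1$. Hence $\Theta\ll R^{\eta+2\ve}$ for $T\leq T_1R^\ve$. Since $5/p<\frac12$, \eqref{5.1} gives
\be\label{5.2}
S(T)\ll R^{\vartheta_d+\eta}=R^{\vartheta-\eta}\qquad(T_0\leq T\leq T_1R^\ve).
\ee

Let $Z(r)$ be the number of $x\in\Z^d+z$ with $\gamma(x)\leq r$. Let $\vp\geq0$ be smooth, supported in $[-1,1]$ and of integral $1$, and write $\vp_T(t)=T\vp(Tt)$. By monotonicity, $Z(R)$ lies between the two values $Z*\vp_{T_1}(R\pm1/T_1)$. At the cost of an error $O(R^n/T_1)=O(R^{\vartheta-\eta})$, it is therefore enough to evaluate $Z*\vp_{T_1}(R)$.

Let $\phi$ be a Schwartz function with $\hat\phi=1$ on $[-1,1]$ and $\hat\phi=0$ outside $[-2,2]$. Decompose
$$
\vp_{T_1}=\vp_{T_1}*\phi_{T_0}+\sum_{T=2^jT_0,\ j\geq1}\vp_{T_1}*(\phi_T-\phi_{T/2}).
$$
The term with index $T$ contributes a sum $S(T)$ to $Z*\vp_{T_1}(R)$. The Schwartz seminorms of the corresponding $\psi$ are $O_A((1+T/T_1)^{-A})$ for every $A$. So the terms with $T>T_1R^\ve$ are negligible, and the other $O(\log R)$ terms are covered by \eqref{5.2}.

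The remaining kernel $k=\vp_{T_1}*\phi_{T_0}$ is treated as in Hlawka's theorem. With negligible error, truncate it smoothly to $|t|\leq2$, and apply Poisson summation. The zero frequency gives $|\cB|R^d+O(R^n/T_1)$. By stationary phase, $\widehat{1_\cB}(\xi)$ is a sum of two terms $b_\pm(\xi)e(\mp h(\pm\xi))$. Here $h(\xi)\sim|\xi|$ is the support function of $\cB$, and the $b_\pm$ are symbols of order $-\frac{d+1}2$. Integration by parts in $t$ gives, for $\xi\in\Z^d\setminus\{0\}$,
$$
\int k(t)(R-t)^d\,\widehat{1_\cB}\big((R-t)\xi\big)\,dt\ll R^{\frac n2}|\xi|^{-\frac{d+1}2}\Big(1+\frac{|\xi|}{T_0}\Big)^{-d}.
$$
The sum over these $\xi$ is $O((RT_0)^{n/2})=O(R^{7n/10})$, and $\frac{7n}{10}\leq\vartheta_d$.

Altogether $\Delta(R)\ll R^{\vartheta-\eta}\log R$, uniformly in $z$. This contradicts the definition of $\vartheta$. We conclude that $\vartheta\leq\vartheta_d$, which is (0.3) and (0.4).

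\begin{theorem}
Let $\cB\subset\R^d$ be a convex body with $C^\infty$ boundary of everywhere positive Gaussian curvature. Then, uniformly in $z\in\R^d$ and $R\geq1$,
$$
\#\big(R\cB\cap(\Z^d+z)\big)=|\cB|R^d+\begin{cases}O_{\cB,\ve}\big(R^{\frac75+\ve}\big)&\text{if }d=3,\\[2pt]
O_{\cB,\ve}\big(R^{\frac{16}7+\ve}\big)&\text{if }d=4.\end{cases}
$$
\end{theorem}

\begin{thebibliography}{L-M-W-Y}

\bibitem[B-I]{B-I} E. Bombieri, H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 13 (1986), 449--472.

\bibitem[B1]{B1} J. Bourgain, \emph{Decoupling inequalities and some mean-value theorems}, arXiv:1406.7862.

\bibitem[B2]{B2} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. 30 (2017), 205--224.

\bibitem[B-D-G]{B-D-G} J. Bourgain, C. Demeter, L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

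\bibitem[B-G]{B-G} J. Bourgain, L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem[B-W]{B-W} J. Bourgain, N. Watt, \emph{Decoupling for perturbed cones and mean square of $|\zeta(\frac12+it)|$}, arXiv:1505.04161.

\bibitem[G-G-W]{G-G-W} S. Gan, S. Guo, H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. 12 (2024).

\bibitem[G]{G} J. Guo, \emph{On lattice points in large convex bodies}, Acta Arith. 151 (2012), 83--108.

\bibitem[G-L-Y-Z]{G-L-Y-Z} S. Guo, Z. K. Li, P.-L. Yung, P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021), 1983--1998.

\bibitem[G-O-Z-Z]{G-O-Z-Z} S. Guo, C. Oh, R. Zhang, P. Zorin-Kranich, \emph{Decoupling inequalities for quadratic forms}, Duke Math. J. 172 (2023), 387--445; arXiv:2011.09451.

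\bibitem[G-Z]{G-Z} S. Guo, P. Zorin-Kranich, \emph{Decoupling for moment manifolds associated to Arkhipov--Chubarikov--Karatsuba systems}, Adv. Math. 360 (2020), 106889.

\bibitem[G-I-O-W]{G-I-O-W} L. Guth, A. Iosevich, Y. Ou, H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{Lattice points in the sphere}, Number Theory in Progress, Vol. 2, de Gruyter, 1999, 883--892.

\bibitem[Hl]{Hl} E. Hlawka, \emph{\"Uber Integrale auf konvexen K\"orpern I}, Monatsh. Math. 54 (1950), 1--36.

\bibitem[H]{H} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. (3) 87 (2003), 591--609.

\bibitem[I-M]{I-M} H. Iwaniec, C. J. Mozzochi, \emph{On the divisor and circle problems}, J. Number Theory 29 (1988), 60--93.

\bibitem[K-N]{K-N} E. Kr\"atzel, W. G. Nowak, \emph{Lattice points in large convex bodies II}, Acta Arith. 62 (1992), 285--295.

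\bibitem[L-Y]{L-Y} X. Li, X. Yang, \emph{An improvement on Gauss's circle problem and Dirichlet's divisor problem}, arXiv:2308.14859.

\bibitem[L-M-W-Y]{L-M-W-Y} E. Lindenstrauss, A. Mohammadi, Z. Wang, L. Yang, \emph{Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms}, arXiv:2503.21064.

\bibitem[M]{M} W. M\"uller, \emph{Lattice points in large convex bodies}, Monatsh. Math. 128 (1999), 315--330.

\bibitem[R]{R} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955), 249--287.

\bibitem[Sc]{Sc} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968), 327--339.

\bibitem[Si]{Si} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945), 340--347.

\end{thebibliography}
\end{document}
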